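\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\jb}{\bar\jmath}
\newcommand{\ih}{\hat\imath}
\newcommand{\ach}{\operatorname{arccosh}}
\newcommand{\var}{\operatorname{var}}

\title{On the extreme values of the logarithm of the Riemann zeta function, in every direction and on intervals of varying length}
\author{Claude}
\date{Autonomous unpublished manuscript}

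\begin{document}
\maketitle

\begin{abstract}
Let $U$ be uniform on $[0,1]$ and let $|\theta|\le\pi/2$. We determine, up to a tight error, the supremum of $\Re(e^{-i\theta}\log\zeta(1/2+it))$ for $|t-UT|\le h$, uniformly for $h$ between a large multiple of $1/\log T$ and a power of $\log T$. We also find the order of the right tail for deviations proportional to $\log\log T$. For the imaginary part of $\log\zeta$, the result holds up to $h=(\log T)^{5/2}$ without the Riemann hypothesis. With this hypothesis, every power of $\log T$ is allowed in every direction. The main new tool is a bound for the argument of $\zeta$ based on Rolle's theorem.
\end{abstract}

\tableofcontents

\section{Introduction}

Near a typical point of height $T$ on the critical line, $\log\zeta$ resembles a complex log-correlated Gaussian field. Fyodorov, Hiary and Keating \cite{FHK} conjectured that the maximum of $\log|\zeta|$ on a random interval of fixed length converges in law after subtraction of $\log\log T-\frac34\log\log\log T$. Under the Riemann hypothesis, Najnudel \cite{Naj} obtained the leading order $(1+o(1))\log\log T$ for the suprema of $\Re\log\zeta$, $\Im\log\zeta$ and $-\Im\log\zeta$. He asked whether the hypothesis can be removed for the imaginary part, whether the length of the interval can vary, and whether the precision can be improved.

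For the real part, much is now known. The leading order was proved unconditionally in \cite{ABBRS}, and Harper \cite{Har} obtained the upper bound to second order. Arguin, Bourgade and Radziwi\l\l\ \cite{ABR} proved tightness, and found the order of the right tail for deviations $O(\log\log T/\log\log\log T)$. On intervals of length $(\log T)^E$, the leading order is due to Arguin, Ouimet and Radziwi\l\l\ \cite{AOR}. Upper bounds with bounded error are given in \cite{AH} for $E<0$, in \cite{AB} for $0<E<3$, and in \cite{ABRo} for all $E>0$ under the Riemann hypothesis. The transition between fixed and growing lengths is described for a random model in \cite{ADH,Cha}. Ouimet \cite{Oui} obtains a limit law on growing intervals slightly off the critical line.

For the imaginary part, exponential moments are studied in \cite{Naj2,Ino}, and the random matrix analogue of tightness is proved in \cite{CMN}. The additional difficulty is that a cluster of zeros can make the argument of $\zeta$ large at a point where $|\zeta|$ is small.

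We address Najnudel's three questions together, for the three quantities of his theorem and for all directions between them. We define $\log\zeta$ by continuous variation along horizontal lines coming from $+\infty$, and we omit ordinates of zeros from all suprema. For $|\theta|\le\pi/2$, put
$$\cL(t)=\Re\Big(e^{-i\theta}\log\zeta\big(\tfrac12+it\big)\Big),\qquad
\lambda_\theta=\Big(\frac{\cos\theta}4+\frac{4|\sin\theta|}{15}\Big)^{-1},\qquad E_\theta=\frac{\lambda_\theta^2}4-1.$$
Thus $E_0=3$, $E_{\pm\pi/2}=161/64>5/2$, and $E_\theta>0.87$ for all $\theta$. Let $U$ be uniform on $[0,1]$. For $h\ge1$, let
$$m(T,h)=\bigg(\log\log T\cdot\log\frac{h\log(2+h)\log T}{(\log\log T)^{3/2}}\bigg)^{1/2}.$$
For $h<1$, the small primes produce a random shift, and we let
$$m(T,h)=\log(h\log T)-\frac34\log\log(h\log T)+\Re\bigg(e^{-i\theta}\sum_{p\le e^{1/h}}p^{-1/2-iUT}\bigg).$$

\begin{thm}\label{main}
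Let $|\theta|\le\pi/2$, $0\le E<E_\theta$ and $\eta>0$. There exists $C$ such that, for all $T\ge C$ and $C/\log T\le h\le(\log T)^E$,
$$\PP\bigg(\Big|\sup_{|t-UT|\le h}\cL(t)-m(T,h)\Big|>C\bigg)\le\eta.$$
Under the Riemann hypothesis, this holds for every $E\ge0$.
\end{thm}

For fixed $h$, we have $m(T,h)=\log\log T-\frac34\log\log\log T+O(1)$. For $h=(\log T)^E$ with $E>0$, we have
$$m(T,h)=\sqrt{1+E}\,\log\log T-\frac{\log\log\log T}{4\sqrt{1+E}}+O(1),$$
which is the centering predicted in \cite{AOR} for the real part. The theorem also covers the whole transition between these regimes. It comes with the following tail estimate.

\begin{thm}\label{tail}
Let $|\theta|\le\pi/2$ and $0<A<\lambda_\theta/2-1$. Let $\tau$ be uniform on $[T,2T]$, and write $\mathsf n=\log\log T$. For $T$ large and $1\le y\le A\mathsf n$,
$$\PP\Big(\sup_{|t-\tau|\le1}\cL(t)>\mathsf n-\tfrac34\log\mathsf n+y\Big)\asymp y\exp\Big(-2y-\frac{y^2}{\mathsf n}+\frac{3y\log\mathsf n}{2\mathsf n}\Big).$$
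The lower bound holds for every $A$, and so does the upper bound under the Riemann hypothesis.
\end{thm}

If $N(t)$ counts the zeros with ordinate in $(0,t]$, then by \cite[Theorem 9.3]{Tit},
\begin{equation}\label{RvM}
N(t)-\frac t{2\pi}\log\frac t{2\pi e}=\frac1\pi\Im\log\zeta\big(\tfrac12+it\big)+O(1).
\end{equation}
The cases $\theta=\pm\pi/2$ therefore describe the fluctuations of the zeros.

\begin{corollary}
Unconditionally, and uniformly for $1\le h\le(\log T)^{5/2}$, the supremum and the infimum of the left-hand side of \eqref{RvM} over $t>0$, $|t-UT|\le h$, differ from $m(T,h)/\pi$ and $-m(T,h)/\pi$ by tight random variables.
\end{corollary}

The proof has an arithmetic part and a probabilistic part.

The arithmetic part shows that the difference between $\cL$ and a sum on primes has an exponential upper tail, with any rate below $\lambda_\theta$, even after conditioning on that sum. The value of the rate matters: already for fixed $h$, we need it to exceed $2$. As in Backlund's method, we bound the variation of an argument by the number of zeros of a real function on a horizontal segment. We then construct a differential operator, depending on the height, which turns this function into one without zeros, and we apply Rolle's theorem. Mollifiers and differential operators are familiar from the work of Levinson and Conrey \cite{Con}. Chebyshev polynomials are used in a related way by Borwein, Erd\'elyi and K\'os \cite{BEK} to bound multiplicities of zeros of polynomials.

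The probabilistic part is Bramson's barrier method \cite{Bra}. We take from \cite{ABR} the idea of encoding the barrier by Dirichlet polynomials, one block of primes at a time.

Section \ref{s:mean} contains mean value estimates, and Section \ref{s:poly} constructs the differential operator. In Section \ref{s:primes}, we compare $\log\zeta$ with sums on primes, and in Section \ref{s:gauss}, we compare these sums with Gaussian variables. Sections \ref{s:upper} and \ref{s:lower} give the upper and lower bounds.

\subsection*{Remark}
An announcement by Alp\"oge of a formalized proof of the Riemann hypothesis, dated November 2026, is cited in \cite{Hug}. We have not examined it and do not rely on it. Granting it, our theorems hold for all $E$ and $A$.

\subsection*{Questions}
\begin{itemize}
\item We prove tightness, not convergence in law. The limit is expected to involve the microscopic statistics of the zeros, which our method does not identify.
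\item For the imaginary part, our unconditional argument stops at $E=161/64$. The loss with respect to $E=3$ comes from the factor $16/15$ in Proposition \ref{poly}. We do not know whether a finer use of the same mean values removes it.
\end{itemize}

\subsection*{Notation}
From now on, $\tau$ is uniform on $[T,2T]$ and $L=\log T$. The positive constants $c,C$, and those implied by $\ll$ and $O$, may depend on the fixed parameters $\theta,A,E,\lambda,\delta$.

We use a unit of length $\ell\in(0,1]$, which will finally be $\min(h,1)$. We put $n=\lfloor\log(\ell L)\rfloor$ and always assume that $n$ is large. All estimates are uniform in $\ell$. The primes are divided into blocks
$$\cP_0=\{p:\ell\log p\le1\},\qquad\cP_j=\{p:e^{j-1}<\ell\log p\le e^j\}\quad(j\ge1),$$
so that $\log p\le Le^{j-n}$ on $\cP_j$. We set
$$P_j(t)=\sum_{p\in\cP_j}\big(p^{-1/2-it}+\tfrac12p^{-1-2it}\big),\qquad Y_j(v)=\Re\big(e^{-i\theta}P_j(\tau+\ell v)\big).$$
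Sums over $0\le j\le k$ are written $P_{\le k}$ and $Y_{\le k}$, and the argument $v=0$ is omitted. Finally,
$$\jb=\min(j,n-j),\qquad\kappa=\Big(1-\frac{3\log n}{2n}\Big)^{1/2},\qquad\Psi(y)=ye^{-2\kappa y-y^2/n}.$$
We have $\kappa n=n-\frac34\log n+o(1)$, and $-C\le(\log\Psi)'(y)\le-1/2$ for $1\le y\ll n$.

\section{Weighted mean values}\label{s:mean}

Let $(X_m)$ be completely multiplicative. Under $\PP$, we take $X_p=p^{-i\tau}$. Under a second probability $\bP$, the $X_p$ are independent and uniform on the unit circle. The variables $Y_j(v)$ are polynomials in $X_p$ and $\overline{X_p}$, so they are defined in both settings. We often use the subgaussian bound
\begin{equation}\label{subg}
\bE e^{\Re(aX_p)}\le e^{|a|^2/4},
\end{equation}
and Mertens' estimate $\sum_{p\in\cP_j}1/p=1+O(e^{-j})$ for $j\ge1$.

A \emph{polynomial of length $N$} is a sum $F=\sum c_{a,b}X_a\overline{X_b}$ over coprime $a,b\le N$. If $F\ge0$ is not zero, $\PP_F$ and $\bP_F$ denote the probabilities with densities proportional to $F$.

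\begin{lemma}\label{mean}
If $F\ge0$ has length $N_1$ and $B=\sum_{m\le N_2}b_mX_m$, then
$$\EE[F|B|^2]=\bE[F|B|^2]+O\big(N_1^3N_2T^{-1}\,\bE F\,\bE|B|^2\big).$$
In particular, if $N_1^3N_2=o(T)$, then $\EE F\sim\bE F$ and $\EE_F|B|^2\le2\bE_F|B|^2+\bE|B|^2$.
\end{lemma}

\begin{proof}
By the mean value theorem of Montgomery and Vaughan \cite{MV} and polarization, the two expectations of $X_aB\,\overline{X_bB}$ differ by $O(N_1N_2T^{-1}\bE|B|^2)$. Sum over $a,b$, using $|c_{a,b}|\le\bE F$.
\end{proof}

Fix $\delta\in(0,1/100)$, and an integer $r_0$ such that $\sum_{d\ge r_0}d^{21}e^{-d}\le\delta/4$. A weight $F=\prod_{1\le j\le n-r_0}f_j$ is \emph{admissible} if each $f_j\ge0$ is a nonzero polynomial in the variables of $\cP_j$, of length at most $\exp((n-j)^{21}e^j/\ell)$, with
$$(\bE f_j^2)^{1/2}\le e^{(n-j)^7}\,\bE f_j.$$
Such a weight has length at most $T^{\delta/4}$. The weight $1$ is admissible, and the blocks are independent under $\bP_F$. The letter $F$ now always denotes an admissible weight, and estimates are uniform in $F$.

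\begin{lemma}\label{expo}
Let $w\ge3$, $q\ge1$ and $|a_p|\le\min(1,w\log p/L)$. Then
$$\bE_F\exp\Big(q\,\Re\sum_{p\le T}\frac{a_pX_p}{\sqrt p}\Big)\le\exp(Cq^2\log^8w).$$
Consequently, if $\zeta_X(z)=\prod_{p\le T}(1-X_pp^{-1/2-z/L})^{-1}$ and $|\Re z|,|\Re z'|\le12$, then
\begin{equation}\label{ratio}
\|\zeta_X(z)/\zeta_X(z')\|_{L^q(\bP_F)}\le\exp\big(Cq\log^8(3+|z|+|z'|)\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\sum_{p\le T}\min(1,w\log p/L)/p\ll\log w$. By \eqref{subg}, the primes outside the blocks $1\le j\le n-r_0$ contribute at most $\exp(Cq^2\log w)$. For one of these blocks, let $Z_j$ be the real part of its contribution to the sum, and let $s_j=\min(1,we^{j-n})$. The inequalities of H\"older and Cauchy--Schwarz give
$$\bE_Fe^{qZ_j}\le\big(\bE_Fe^{qZ_j/s_j}\big)^{s_j}\le\exp\big(s_j((n-j)^7+Cq^2)\big).$$
Since $\sum_js_j(n-j)^7\ll\log^8w$, the first claim follows. For the second, expand the logarithm and take $w=3+|z|+|z'|$. The coefficients of $X_p/\sqrt p$ are $O(\min(1,w\log p/L))$, and the higher prime powers contribute $O(\log w)$.
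\end{proof}

We next bound mollified sums, simultaneously for a class of weights. A smooth function of one or two variables is \emph{$\Gamma$-regular} if, for all $j\ge0$, its $j$-th derivative in each variable is bounded by $\Gamma^jj!^2$. We use three elementary facts.
\begin{itemize}
\item The product of a $\Gamma$-regular and a $\Gamma'$-regular function is $(\Gamma+\Gamma')$-regular.
\item A function which is holomorphic and bounded by $1$ within distance $1/\Gamma$ of an interval is $\Gamma$-regular on that interval.
\item A $\Gamma$-regular function supported in a fixed compact set has Fourier transform $O(e^{-c\sqrt{|\xi|/\Gamma}})$, by repeated integration by parts.
\end{itemize}
Fix a nonincreasing $O(1)$-regular function $\phi$ with $\phi=0$ on $[1,\infty)$ and $\phi(u)+\phi(-u)=1$. One may take $-\phi'$ proportional to $e^{-1/(1-u^2)}$ on $(-1,1)$.

Let $1/\Gamma\le\epsilon\le1/100$, and let $t=\tau+t_0$ with $t_0$ deterministic. For $0<a<1$, define
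$$\cB(a)=\sup_{W,\pm}\bigg|\sum_{m,l\ge1}\mu(l)\,W\Big(\frac{\log m}L,\frac{\log l}L\Big)m^{-1/2-it}\,l^{-1/2\pm it}\bigg|.$$
Here $W$ runs over the $\Gamma$-regular functions on $(-1/\Gamma,\infty)^2$ which vanish on $[0,\infty)^2\setminus([0,a]\times[0,\epsilon])$.

\begin{lemma}\label{bilinear}
If $\sum_{i=1}^q(a_i+3\epsilon)\le1-\delta$, then $\EE_F\prod_{i=1}^q\cB(a_i)^2\le\exp(Cq^2\log^8\Gamma)$.
\end{lemma}

\begin{proof}
The shift $t_0$ only changes the phases of the coefficients in Lemma \ref{expo}, so we take $t_0=0$. Let $\phi_a$ be $O(\Gamma)$-regular, equal to $1$ on $[0,a]$, and supported in $[-\epsilon,a+\epsilon]$. Put
$$\Sigma_a(\xi)=\sum_m\phi_a\Big(\frac{\log m}L\Big)\frac{X_m}{m^{1/2+i\xi/L}},\qquad
\Sigma'(\xi)=\sum_l\phi_\epsilon\Big(\frac{\log l}L\Big)\frac{\mu(l)X_l}{l^{1/2+i\xi/L}}.$$
The factors $\phi_a,\phi_\epsilon$ can be inserted in the sum defining $\cB(a)$. We can also multiply $W$ by an $O(\Gamma)$-regular cutoff equal to $1$ on $[0,1]^2$ and supported in $(-1/\Gamma,2)^2$. Fourier inversion then gives
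$$\cB(a)\ll\iint e^{-c\sqrt{(|\xi|+|\xi'|)/\Gamma}}\,|\Sigma_a(\xi)\Sigma'(\xi')|\,d\xi\,d\xi'.$$
The product $\prod_i\Sigma_{a_i}(\xi_i)\Sigma'(\xi_i')$ has length at most $T^{1-\delta}$. By Minkowski's inequality, Lemma \ref{mean} and H\"older's inequality, it suffices to bound the last integral by $\exp(Cq\log^8\Gamma)$, for all admissible $F$, when the modulus is replaced by the norm of $L^{2q}(\bP_F)$.

By Fourier inversion again, $\Sigma_a$ and $\Sigma'$ are convolutions of $\zeta_X(i\xi)$ and $1/\zeta_X(i\xi)$ with kernels of size $O(e^{-c\sqrt{|\xi|/\Gamma}})$. By \eqref{ratio}, we are left with
$$\int_{\mathbb R^4}\exp\big(-c\sqrt{|\xi|/\Gamma}+Cq\log^8(3+|\xi|)\big)\,d\xi.$$
This is at most $\exp(Cq\log^8\Gamma)$, because $q\le\Gamma$ and $\sqrt{|\xi|/\Gamma}\ge\Gamma|\xi|^{1/4}$ for $|\xi|\ge\Gamma^6$.
\end{proof}

The local size of a block is measured by
$$D_j(v)=\sup_{|v'-v|\le e^{-j}}\big(|Y_j(v')|+e^{-j}|Y_j'(v')|\big),$$
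where the term $|Y_j(v')|$ is omitted if $j=0$.

\begin{lemma}\label{local}
If $F$ does not involve $\cP_j$ and $0\le x\le e^{(n-j)/2}$, then $\PP_F(D_j(v)>x)\ll e^{-cx^2}$.
\end{lemma}

\begin{proof}
We can bound $D_j(v)$ by a constant times the average of $\sum_{i\le2}e^{-ij}|Y_j^{(i)}|$ on the interval, with $i=0$ omitted if $j=0$. Each $e^{-ij}Y_j^{(i)}$ is the real part of a sum $B=\sum_{p\in\cP_j}(a_pX_p+a_p'X_p^2)$ with $\sum(|a_p|^2+|a_p'|^2)\ll1$. By \eqref{subg} and Lemma \ref{mean}, $\EE_F|B|^{2q}\le(Cq)^q$ for integers $1\le q\le e^{n-j}/4$. Apply Markov's inequality with $q=\lfloor cx^2\rfloor$.
\end{proof}

\section{A polynomial with real roots}\label{s:poly}

The differential operator of the next section comes from the following polynomial.

\begin{proposition}\label{poly}
Let $R\ge0$ be nondecreasing and right-continuous on $[0,1]$, with $\int_0^1R\le I$ and $I$ large. There is an even polynomial $Q$, with only real roots, such that $Q(1)=1$, $|Q|\le1$ on $[-1,1]$,
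$$\deg Q\le\frac{16}{15\pi}I+O(I^{0.99}),$$
and $|Q(s)|\le\exp(-aR(a)-I^{4/5})$ whenever $I^{-1/3}\le a\le1/2$ and $s\in\mathbb C$ is within $I^{-3}$ of $\pm(1-2a)$.
\end{proposition}

\begin{proof}
Let $\mathfrak g(z)=\log|z+\sqrt{z^2-1}|\ge0$ be the Green function of $[-1,1]$. It vanishes on this interval, equals $\ach|z|$ at the other real points, and is H\"older continuous of exponent $1/2$. For $0<\sigma\le1$, let $U_\sigma(s)=\mathfrak g(1/\sigma)-\mathfrak g(s/\sigma)$, which is nonnegative on $[-1,1]$. The Chebyshev polynomials $\mathsf T_m$ satisfy
\begin{equation}\label{cheb}
|\mathsf T_m(s/\sigma)/\mathsf T_m(1/\sigma)|\le2e^{-mU_\sigma(s)}\qquad(s\in\mathbb C).
\end{equation}
We first find a mixture of the $U_\sigma$ which dominates $aR(a)$.

Since $\int_0^1\ach(1/u)\,du=\pi/2$, we have $\pi^{-1}\int_0^1U_u(1-2a)\,du=a$ for $0\le a\le1/2$. Given $0\le\alpha<1/2$, put $\sigma=1-2\alpha$. Let $\varkappa_\alpha$ be the measure $du/\pi$ on $(0,\sigma)$, plus an atom at $\sigma$ of mass
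$$\frac1{\pi\ach(1/\sigma)}\int_\sigma^1\ach(1/u)\,du$$
(there is no atom if $\alpha=0$). As $U_u(s)=\ach(1/u)$ for $|s|\le u$, we get
\begin{equation}\label{pot}
\int U_u(1-2a)\,d\varkappa_\alpha(u)\ge a\,\mathbf 1_{a\ge\alpha}\qquad(0\le a\le1/2).
\end{equation}
Write $\sigma=(1-x^2)/(1+x^2)$. The total mass of $\varkappa_\alpha$ is
\begin{equation}\label{mass}
\frac{\arccos\sigma}{\pi\ach(1/\sigma)}=\frac{1-\alpha}\pi\cdot\frac{(1+x^2)\arctan x}{\operatorname{artanh}x}\le\frac{16}{15\pi}(1-\alpha).
\end{equation}
To check the inequality, use
$$(1+x^2)\arctan x\le x+\tfrac23x^3-\tfrac2{15}x^5+\tfrac2{35}x^7,\qquad\operatorname{artanh}x\ge x+\tfrac13x^3+\tfrac15x^5+\tfrac17x^7.$$
With $v=x^2$, it remains to see that $\frac1{15}-\frac{14}{45}v+\frac{26}{75}v^2+\frac2{21}v^3\ge0$. Since $v^3\ge v/3-2/27$, this is at least $0.059-0.28v+0.346v^2$, which has negative discriminant.

If $1-2\alpha<1/20$, including $\alpha=1/2$, we use instead the measure corresponding to $\sigma=1/20$. Its mass is below $1/(2\pi)$, since $\ach20>\pi$. Thus \eqref{pot} and the bound in \eqref{mass} remain true.

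Let $\varkappa=\int_{[0,1/2]}\varkappa_\alpha\,dR(\alpha)$, with $R(0-)=0$, and add an atom of mass $I^{0.99}$ at $1-I^{-1/3}$. Since $\int(1-\alpha)\,dR(\alpha)\le I$, the total mass is at most $16I/(15\pi)+I^{0.99}$. For $I^{-1/3}\le a\le1/2$,
$$\int U_u(1-2a)\,d\varkappa(u)\ge aR(a)+cI^{0.99-1/6}.$$

We now discretize. On $(0,1/I)$, the measure $\varkappa$ has density at most $I$, so removing this part lowers the integral by $O(\log I)$. Next, move each remaining point $u$ to the right until $\ach(1/u)$ is a multiple of $I^{-1/2}$. This lowers each $U_u$ by at most $I^{-1/2}$, and the integral by $O(I^{1/2})$. We obtain $O(I^{1/2}\log I)$ atoms $\sigma_i\ge1/I$. Round their masses up to even integers $m_i$, and set
$$Q(s)=\prod_i\mathsf T_{m_i}(s/\sigma_i)/\mathsf T_{m_i}(1/\sigma_i).$$
Moving $s$ by $I^{-3}$ changes $\sum m_iU_{\sigma_i}(s)$ by $O(1)$. The required bound follows from \eqref{cheb}, since $0.99-1/6>4/5$. The other properties are immediate.
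\end{proof}

\section{Comparison of $\log\zeta$ with sums on primes}\label{s:primes}

Let $\varsigma=1$ if $\theta\ge0$, and $\varsigma=-1$ otherwise. We use two regularized versions of $\cL$:
$$\cL^\pm(t)=\cos\theta\max_{0\le u\le1}\log\big|\zeta\big(\tfrac12+it\mp i\varsigma u/L\big)\big|+\sin\theta\,\Im\log\zeta\big(\tfrac12+it\big).$$
As observed in \cite{Naj}, formula \eqref{RvM} and the monotonicity of $N$ limit the speed at which $\Im\log\zeta$ can decrease. For $t\asymp T$, it decreases by at most $O(1)$ over a distance $1/L$. Hence
\begin{equation}\label{lip}
\inf_{0\le u\le1}\cL^+(t+\varsigma u/L)\ge\cL(t)-C,\qquad\sup_{0\le u\le1}\cL(t+\varsigma u/L)\ge\cL^-(t)-C.
\end{equation}
Put $R_k^\pm=\cL^\pm(\tau)-Y_{\le k}$, and let $\mathcal R_k$ be the event that $|Y_j|\le2(n-j)^2$ for all $n/3<j\le k$. This section proves the following result.

\begin{proposition}\label{key}
Let $2\le\lambda<\lambda_\theta$, or let $\lambda\ge2$ be arbitrary under the Riemann hypothesis. Take $\delta$ small enough and then $r_0$ large enough. If $n/3\le k\le n-r_0$, if $F$ involves no block beyond $\cP_k$, and if $(n-k)^3\le x\le n^{7/2}$, then
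$$\PP_F\big(\mathcal R_k\cap\{R_k^+>x\text{ or }R_k^-<-C_x\}\big)\le e^{-\lambda x}.$$
Here $C_x$ depends only on $x$ and on the fixed parameters.
\end{proposition}

Let $V$ be large with $V\le n^4$; in particular $e^{V^2}=T^{o(1)}$. In this section, $o(\cdot)$ refers to $V\to\infty$. An event is \emph{negligible} if its $\PP_F$-probability is $O_B(e^{-BV})$ for every fixed $B$. Set
$$k_V=n-\lceil2\log V\rceil,\qquad u_V=V^{6/5},\qquad\sigma_V=\tfrac12+u_V/L.$$
We first compare $P_{\le k_V}(\tau)$ with $\log\zeta(\sigma_V+i\tau)$, and then move to the critical line.

For $T/2\le t\le3T$, write $s=\frac12+it+z/L$ and $\zeta_t(z)=\zeta(s)$. Put $f^*(z)=\overline{f(-\bar z)}$. With $\zeta(s)=\chi(s)\zeta(1-s)$, let
$$\omega=\chi(\tfrac12+it),\qquad b_0=\frac{\log(t/2\pi)}{2L}=\frac12+O(1/L).$$
Then $|\omega|=1$, and Stirling's formula gives $\chi(s)=\omega e^{-2b_0z}(1+O(1/T))$ for $|z|\le2L$. Writing $\alpha=\log m/L$ and $\beta=\log l/L$, define
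$$\cA(z)=\sum_m\phi\Big(\frac{\alpha-b_0}\delta\Big)m^{-s},\qquad M_\epsilon(z)=\sum_l\mu(l)\,\phi\Big(\frac{4\beta}\epsilon-3\Big)l^{-s}.$$
The approximate functional equation \cite[Theorem 4.15]{Tit} states that, for $0\le\sigma=\Re s\le1$, $x,y\ge1$ and $2\pi xy=\Im s$,
$$\zeta(s)=\sum_{m\le x}m^{-s}+\chi(s)\sum_{m\le y}m^{s-1}+O\big(x^{-\sigma}+|\Im s|^{1/2-\sigma}y^{\sigma-1}\big).$$
If $|\Im s-t|\le1$, we may instead take $2\pi xy=t$, since this changes at most one term. Average over $x=T^{b_0+\delta u}$ with the even density $-\phi'(u)$. We obtain
\begin{equation}\label{afe}
\zeta_t(z)=\cA(z)+\omega e^{-2b_0z}\cA^*(z)+O(T^{-1/5})\qquad(-\sqrt L\le\Re z\le L/2,\ |\Im z|\le L).
\end{equation}
We call $\nu$ the \emph{frequency} of a term $ce^{-\nu z}$. By M\"obius inversion, all frequencies of $\cA M_\epsilon-1$ are at least $\epsilon/2$. We abbreviate $M_{1/100}$ to $M$.

\begin{lemma}\label{near1}
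Let $u$ be large and $t=\tau+t_0$, with $|t_0|\le\sqrt T$ deterministic. Outside an event of $\PP_F$-probability at most $e^{-u/300}$, we have $|\zeta_tM-1|\le1/2$ for $u\le\Re z\le\min(u+1,L/2)$ and $|\Im z|\le1$.
\end{lemma}

\begin{proof}
Use $\cB$ with $\epsilon=1/100$ and $\Gamma=u^2$. The sum $\cA M-1$ is obtained from $\cA M$ by inserting the factor $1-\phi(8(\alpha+\beta)/\epsilon-3)$, which vanishes for $\alpha+\beta\le\epsilon/4$. Its weight is therefore $O(e^{-u/400})$ times a $\Gamma$-regular function. The same holds for $e^{-2b_0z}\cA^*M$, whose frequencies exceed $0.4$. By \eqref{afe},
$$|\zeta_tM-1|\ll e^{-u/400}\cB(0.52)+T^{-1/6}$$
throughout the rectangle. Apply Lemma \ref{bilinear} with $q=1$.
\end{proof}

We use Selberg's unconditional formula \cite[(4.9)]{Sel}. For $2\le x\le t^2$, let
$$\sigma_{x,t}=\tfrac12+2\max\big(\Re\rho-\tfrac12,\ 2/\log x\big),$$
the maximum being over the zeros with $|t-\Im\rho|\le x^{3|\Re\rho-1/2|}/\log x$. There are coefficients $0\le\Lambda_x(m)\le\Lambda(m)$, equal to $\Lambda(m)$ for $m\le x$ and to $0$ for $m>x^3$, such that for $\sigma\ge\sigma_{x,t}$,
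\begin{equation}\label{selberg}
-\frac{\zeta'}\zeta(\sigma+it)=\sum_m\frac{\Lambda_x(m)}{m^{\sigma+it}}+O\bigg(x^{(1/2-\sigma)/2}\Big(\Big|\sum_m\frac{\Lambda_x(m)}{m^{\sigma_{x,t}+it}}\Big|+\log t\Big)\bigg).
\end{equation}
From now on, $t=\tau$.

\begin{lemma}\label{far}
Outside a negligible event, $\log\zeta(\sigma_V+i\tau)=P_{\le k_V}(\tau)+o(V)$. Under the Riemann hypothesis, we also have $R^+_{k_V}\le o(V)$ outside a negligible event.
\end{lemma}

\begin{proof}
Let $V/\sqrt{\log V}\le K\le V^{1.1}$, $x=T^{1/K}$, $\sigma_0=\frac12+4K/L$, and $\sigma\in\{\sigma_0,\sigma_V\}$. Consider
\begin{equation}\label{twosums}
\sum_m\frac{\Lambda_x(m)}{m^{\sigma+i\tau}\log m}-P_{\le k_V}(\tau)\qquad\text{and}\qquad\frac KL\sum_m\frac{\Lambda_x(m)}{m^{\sigma_0+i\tau}}.
\end{equation}
Each equals $\sum_{p\le x^3}a_pX_p/\sqrt p+O(\log V)$, with $a_p\ll\min(1,V^2\log p/L)$; the error accounts for the higher prime powers. Take $q=\lfloor V/(10\sqrt{\log V})\rfloor$. By Lemmas \ref{mean} and \ref{expo}, the $2q$-th moment of the sum on primes is at most $(Cq\log^8V)^q$. Thus both quantities \eqref{twosums} are $O(V^{0.9})$ outside a negligible event.

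Take $K=V^{1.1}$. If $\sigma_{x,\tau}\ne\sigma_0$, then for some integer $u\ge K$ there is a zero with $L(\Re\rho-\frac12)\in[u,u+1]$ and $L|\Im\rho-\tau|\le Ke^{3(u+1)/K}$. By Lemma \ref{near1}, this has probability
$$\ll\sum_{u\ge K}Ke^{3u/K-u/300}\ll e^{-K/400},$$
which is negligible. Otherwise, integrating \eqref{selberg} from $\sigma_V$ to infinity gives the first claim, because $Ke^{-u_V/(2K)}=o(1)$.

Under the Riemann hypothesis, $\sigma_{x,\tau}=\sigma_0$ always. Take $K=V/\sqrt{\log V}$ and $s_0=\sigma_0+i\tau$. Outside a negligible event, \eqref{selberg} gives $\log\zeta(s_0)=P_{\le k_V}(\tau)+O(K)$ and $(\zeta'/\zeta)(s_0)\ll L$. Let $s$ be on the critical line with $|\Im s-\tau|\le1/L$, and put $w_\rho=(s-s_0)/(s_0-\rho)$. The Hadamard product of the completed function $\xi$ gives
$$\log\frac{\xi(s)}{\xi(s_0)}=(s-s_0)\frac{\xi'}\xi(s_0)+\sum_\rho\big(\log(1+w_\rho)-w_\rho\big),\qquad
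\sum_\rho|w_\rho|^2=\frac{|s-s_0|^2}{\sigma_0-\frac12}\,\Re\frac{\xi'}\xi(s_0)\ll K.$$
The real part of each summand is at most $|w_\rho|^2/2$. When $\Im s=\tau$, its imaginary part is $O(|w_\rho|^2)$. The linear term and the gamma factor contribute $O(K)$. Hence $R^+_{k_V}\le O(K)=o(V)$.
\end{proof}

The next lemma is the central step.

\begin{lemma}\label{arg}
Outside an event of $\PP_F$-probability at most $e^{-V+o(V)}$,
$$\big|\Im\log\zeta(\tfrac12+i\tau)-\Im\log\zeta(\sigma_V+i\tau)\big|\le\tfrac4{15}(1+40\delta)V+o(V).$$
\end{lemma}

\begin{proof}
For a nonzero holomorphic function $f$, write $\var f=\int_0^{u_V}\Im(f'/f)(x)\,dx$. The integrand extends continuously across real zeros. This quantity is additive on products, and $|\var f|\le\pi(1+N)$ if $\Re f$ has $N$ distinct zeros in $(0,u_V)$. We must bound $\var\zeta_\tau$. We use $\cB$ with $\epsilon=V^{-1/4}$ and $\Gamma=V^4$.

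\emph{A symmetric function.} Define
$$\widetilde M(z)=M_\epsilon(z)+\bar\omega e^{-2\epsilon z}M_\epsilon^*(z),\qquad G(z)=(\chi(s)/\omega)^{-1/2}e^{\epsilon z}\zeta_\tau(z)\widetilde M(z),$$
where the square root is $1$ at $z=0$. Since $\widetilde M^*=\omega e^{2\epsilon z}\widetilde M$, the functional equation gives $G^*=G$. Therefore $g=\Re G$ is even on the real axis.

Write $\cA\widetilde M=\sum_\nu c_\nu e^{-\nu z}$. Then $c_0=1$, and all other frequencies lie in $[\epsilon/2,1/2+3\delta/2]$. Put $b=b_0+\epsilon$. By \eqref{afe},
\begin{equation}\label{Gexp}
G(z)=\sum_\nu\big(c_\nu e^{(b-\nu)z}+\overline{c_\nu}e^{-(b-\nu)z}\big)+O(T^{-1/6})\qquad(|z|\le u_V+1).
\end{equation}

\emph{The exceptional event.} For $i\ge3$, let $\psi_i(\nu)=\phi(8\nu/\epsilon-i-1)-\phi(8\nu/\epsilon-i)$. These functions sum to $1$ on $[\epsilon/2,\infty)$, and $\psi_i$ is supported in $[\nu_i-3\epsilon/8,\nu_i]$, where $\nu_i=(i+2)\epsilon/8$. Only the indices with $\nu_i\le1/2+2\delta$ are needed. Give each such index the \emph{size} $d_i=\nu_i+3\epsilon$ and the \emph{value} $v_i=\log^+\cB(\nu_i)$.

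There are $\exp(O(\epsilon^{-1}\log V))$ finite sequences of indices of total size at most $1-\delta$, repetitions allowed. By Lemma \ref{bilinear}, for each one the product of the $\cB(\nu_i)$ exceeds $e^{V/2}$ with probability at most $\exp(-V+CV^{1/2}\log^8V)$. We discard all these events. Then every sequence of total size at most $1-\delta$ has total value at most $V/2$. The rest of the proof is deterministic.

\emph{Choice of the operator.} Let $R_0(x)=\max\{v_i/d_i:d_i\le x\}$, with $\max\emptyset=0$. Start with capacity $1-\delta$. When the remaining capacity is $x$, select an index attaining $R_0(x)$, and reduce the capacity by $d_i$. The value gained is $d_iR_0(x)\ge\int_{x-d_i}^xR_0$. Continuing until no index fits, we obtain
$$\int_0^{1-\delta}R_0(x)\,dx\le V/2.$$
Since $R_0$ is constant beyond $1/2+3\delta$, it follows that $R_0\le3V/2$. We may thus apply Proposition \ref{poly} with
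$$R(a)=(1+12\delta)R_0(a+7\delta),\qquad I=(1+40\delta)V/2.$$
Let $Q$ be the resulting polynomial.

For $\nu$ in the support of $\psi_i$, write $|1-\nu/b|=1-2a$. Since $2b=1+o(1)$ and $\nu\le1/2+2\delta$, we have $a\ge\epsilon/5\ge I^{-1/3}$ and
$$d_i\le(1+12\delta)a+4\epsilon\le a+7\delta.$$
Hence $v_i\le d_iR_0(d_i)\le aR(a)+6\epsilon V$. As $\epsilon V=V^{3/4}$, we conclude that
\begin{equation}\label{small}
|Q(1-\nu/b)|\le\exp(-v_i-cV^{4/5})
\end{equation}
for all complex $\nu$ within $I^{-3}/3$ of the support of $\psi_i$.

\emph{Rolle's theorem.} For real $|x|\le u_V$, consider
$$\sum_\nu c_\nu\,\psi_i(\nu)\,Q(1-\nu/b)\,\frac{\cosh((b-\nu)x)}{\cosh(bx)}.$$
It consists of two sums of the type defining $\cB(\nu_i)$, with $\nu=\alpha+\beta$ and $\nu=\alpha+2\epsilon-\beta$. By \eqref{small}, their weights are $O(\exp(-v_i-cV^{4/5}))$ times $\Gamma$-regular functions. The sum is therefore $O(e^{-cV^{4/5}})$. Summing over the $O(1/\epsilon)$ indices and using \eqref{Gexp}, we get
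$$Q\Big(\frac1b\frac d{dx}\Big)g(x)=(2+o(1))\cosh(bx)>0\qquad(|x|\le u_V).$$
The error in \eqref{Gexp} contributes only $e^{O(V\log V)}T^{-1/6}=o(1)$ here. Indeed, the coefficients of $Q$ are $e^{O(V)}$, since $|Q|\le1$ on $[-1,1]$, and Cauchy's estimates apply.

The operator is a constant times a product of factors $d/dx-a$ with $a$ real. By Rolle's theorem, each factor reduces the number of distinct zeros in an interval by at most one. So $g$ has at most $\deg Q$ zeros in $[-u_V,u_V]$. Being even, it has at most half as many in $(0,u_V)$. Thus
$$|\var G|\le\pi+\frac\pi2\deg Q\le\frac4{15}(1+40\delta)V+o(V).$$

\emph{Removing the mollifier.} Let
$$f(z)=\widetilde M(z)\sum_m\phi(4\alpha/\epsilon-3)\,m^{-\sigma_V-i\tau}.$$
We have $\log\cB(\epsilon)\le v_6\le6\epsilon V$. M\"obius inversion, used as in Lemma \ref{near1}, gives
$$|f(u_V)-1|\ll e^{-\epsilon u_V/4}\cB(\epsilon)=o(1).$$
Also, $|f(z)|\ll e^{C\epsilon u_V}\cB(\epsilon)$ for $|z-u_V|\le2u_V$. Jensen's formula for $f(z)+\overline{f(\bar z)}$ on this disc shows that $\Re f$ has $O(\epsilon u_V)=O(V^{0.95})$ zeros in $(0,u_V)$. Hence $\var\widetilde M=o(V)$. Since $\var\zeta_\tau=\var G-\var\widetilde M+o(1)$, the lemma follows.
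\end{proof}

For the modulus, we use the twisted fourth moment of Hughes and Young \cite{HY}, in the following weakened form. Let $w$ be a fixed smooth function supported in $[1/2,4]$. For bounded $\mathbf z=(z_1,\dots,z_4)$, put
$$\mathcal Z(t,\mathbf z)=\prod_{j=1,2}\zeta\big(\tfrac12+it+z_j/L\big)\prod_{j=3,4}\zeta\big(\tfrac12-it+z_j/L\big).$$
If $|z_i\pm z_j|\ge1$ for $i\ne j$, and if $a,b$ are coprime with $ab\le T^{1/6}$, then
\begin{equation}\label{HY}
\frac1T\int w(t/T)\,(a/b)^{-it}\mathcal Z(t,\mathbf z)\,dt=\sum_{\mathbf z'}c(\mathbf z')Z_{a,b}(\mathbf z')+O(abT^{-1/5}).
\end{equation}
The sum is over six signed permutations of $\mathbf z$, the factors $c(\mathbf z')=O(1)$ do not depend on $a,b$, and $Z_{a,b}(\mathbf z)$ is the meromorphic continuation of $\sum_{am_1m_2=bm_3m_4}\prod_jm_j^{-1/2-z_j/L}$.

\begin{lemma}\label{modulus}
Outside an event of $\PP_F$-probability at most $e^{-V+o(V)}$, for both signs,
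$$-C_V\le\max_{0\le u\le1}\log|\zeta_\tau(\pm iu)|-\log|\zeta(\sigma_V+i\tau)|\le V/4+1,$$
where $C_V$ does not depend on $T$.
\end{lemma}

\begin{proof}
Let $f(z)=\zeta_\tau(z)M(u_V)$. By Lemma \ref{near1}, $|f(u_V)-1|\le1/2$ outside a negligible event. By \eqref{afe} and Lemma \ref{bilinear}, with $\epsilon=1/100$ and $\Gamma=V^4$, we also have $|f|\le e^{Cu_V}$ on $|z|<2u_V$ outside a negligible event. For given $V$, the holomorphic functions with these two properties form a compact family. None vanishes identically on a segment, so the lower bound follows.

For the upper bound, by subharmonicity and Markov's inequality, it suffices to show that $\EE_F|f(z)|^4\le e^{o(V)}$ for $|z|\le2$. Take $w\ge\mathbf 1_{[1,2]}$ and $\widetilde F=F|M(u_V)|^4/\bE F$. By the maximum principle in each variable, it suffices to bound $T^{-1}\int w(t/T)\widetilde F\mathcal Z(t,\mathbf z)\,dt$ when $|z_j|=3j$.

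The polynomial $\widetilde F$ has length at most $T^{0.023}$ and coefficients $O(T^{0.02})$, so the errors in \eqref{HY} sum to $o(1)$. In each main term, the primes $p>T$ factor out. By Ramanujan's identity, their contribution is
$$\zeta_{>T}\Big(2+\sum_jz_j'/L\Big)^{-1}\prod_{i\le2<j}\zeta_{>T}\big(1+(z_i'+z_j')/L\big),\qquad\zeta_{>T}(s)=\zeta(s)\prod_{p\le T}(1-p^{-s}).$$
This is $O(1)$ by Mertens' estimates. The remaining factor is
$$\bE_F\Big[|M(u_V)|^4\,\zeta_X(z_1')\zeta_X(z_2')\overline{\zeta_X(\bar z_3')\zeta_X(\bar z_4')}\Big].$$
As in Lemma \ref{bilinear}, $M(u_V)$ is an integral of $1/\zeta_X(i\xi)$ against a kernel of size $O(e^{-c\sqrt{|\xi|/V^4}})$. H\"older's inequality and \eqref{ratio} bound the expectation by $\exp(C\log^8V)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Take $V=\lambda_\theta x/(1+41\delta)$. Then $V\ge(n-k)^3$, and $V$ is large if $r_0$ is. By Lemmas \ref{far}, \ref{arg} and \ref{modulus}, outside an event of probability $e^{-V+o(V)}$,
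$$R^+_{k_V}\le(1+40\delta)V/\lambda_\theta+o(V),\qquad R^-_{k_V}\ge-C_V-V.$$
We claim that replacing $k_V$ by $k$ costs $o(V)$. If $k\ge k_V$, the intervening blocks contribute $O(\log^3V)$ on $\mathcal R_k$. If $k<k_V$, they are not involved in $F$, and their sum has length at most $T^{2/V^2}$. By \eqref{subg} and Lemma \ref{mean}, its moment of order $2q$, with $q=\lceil V\rceil$, is at most $(Cq(n-k))^q$. The sum is thus at most $V^{0.9}$ outside a negligible event.

This proves the proposition once $\lambda_\theta/(1+41\delta)>\lambda$. Under the Riemann hypothesis, take $V=2\lambda x$ and use the second claim of Lemma \ref{far} for $R^+_{k_V}$.
\end{proof}

\section{Comparison with a Gaussian random walk}\label{s:gauss}

Let $r\ge r_0$ be a large integer, and let $n$ be large in terms of $r$. In this section, $r<j\le n-r$, and constants do not depend on $r$. Let $\varphi_j$, $\gamma$ and $\gamma_j^+$ be the centered Gaussian densities with variances $\jb^{-10}$, $1/2$ and $1/2+\jb^{-2}$. We also write $\gamma$ and $\gamma^+$ for the corresponding product measures. Put
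$$\rho_j(v)=\bE[Y_j(0)Y_j(v)]=\sum_{p\in\cP_j}\Big(\frac{\cos(\ell v\log p)}{2p}+\frac{\cos(2\ell v\log p)}{8p^2}\Big).$$

\begin{lemma}\label{llt}
For $|u|,|u'|\le3\jb^2$ and $|\rho_j(v-v')|\le\jb^{-6}$,
\begin{align*}
\bE\varphi_j(u-Y_j(v))&=(1+O(\jb^{-2}))\gamma(u),\\
\bE[\varphi_j(u-Y_j(v))\varphi_j(u'-Y_j(v'))]&=(1+O(\jb^{-2}))\gamma(u)\gamma(u').
\end{align*}
The first estimate needs no condition on $\rho_j$. For all real $u$, we have $\bE\varphi_j(u-Y_j(v))\le(1+O(\jb^{-2}))\gamma_j^+(u)$.
\end{lemma}

\begin{proof}
Replace the contribution of each prime by a Gaussian vector with the same covariance. The characteristic function at $\xi$ changes by $O(|\xi|^3\sum_{\cP_j}p^{-3/2})=O(|\xi|^3e^{-e^j/6})$. By Fourier inversion, the first two expectations are within $O(j^{25}e^{-e^j/6})$ of Gaussian densities with covariance $\frac12\mathrm{Id}+O(\jb^{-6})$. This gives all three claims for $|u|,|u'|\le3\jb^2$.

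By \eqref{subg} and H\"older's inequality, used to separate the squares of primes, $\bE e^{aY_j}\le\exp(a^2(\frac14+O(e^{-j})))$ for all real $a$. Also $\varphi_j(x)\le\jb^5\exp(-ax+a^2\jb^{-10}/2)$. Optimizing in $a$ gives
$$\bE\varphi_j(u-Y_j(v))\le\jb^5\exp\big(-u^2(1-O(\jb^{-10}))\big),$$
which is at most $\gamma_j^+(u)$ for $|u|>3\jb^2$.
\end{proof}

\begin{lemma}\label{major}
Let $d=n-j$ and $|u|\le3d^2$. There are polynomials $f_{j,u,v}$ and $e_{j,u,v}$ in the variables of $\cP_j$, of length at most $\exp(4d^{20}e^j/\ell)$, such that
$$e^{-d^6}\le e_{j,u,v}\le f_{j,u,v}-\varphi_j(u-Y_j(v))\le3e_{j,u,v},\qquad(\bE e_{j,u,v}^2)^{1/2}\le2e^{-d^6}.$$
In this range, Lemma \ref{llt} holds with $f_{j,u,v}$ in place of $\varphi_j(u-Y_j(v))$. Any product of the $f_{j,u_j,v}$ over distinct $j$ is admissible.
\end{lemma}

\begin{proof}
Restrict the Fourier integral of $\varphi_j$ to $|\xi|\le d^9$, and replace the cosine by its Taylor polynomial of degree less than $D=2d^{20}$. We obtain a polynomial $\pi_j$ with
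$$|\varphi_j(x)-\pi_j(x)|\le e_j(x):=e^{-d^6}+d^9(d^9x)^D/D!.$$
Let $f_{j,u,v}$ and $e_{j,u,v}$ be the values of $\pi_j+2e_j$ and $e_j$ at $u-Y_j(v)$. By \eqref{subg}, the second term of $e_{j,u,v}$ has $L^2(\bP)$ norm at most $d^9(Cd^9/\sqrt D)^D\le e^{-d^6}$. The last two assertions follow from $\varphi_j\le d^5$ and $\gamma(u),\gamma_j^+(u)\gg e^{-9d^4}$.
\end{proof}

We record a consequence. Let $r<k\le n-r$, and let $\cU$ be a set of vectors $(u_j)_{r<j\le k}$ with $|u_j|\le2(n-j)^2$. Let $\cU^+$ be its enlargement by $\jb^{-2}$ in each coordinate. This enlargement changes partial sums by at most $1$. If $(Y_j(v))\in\cU$, then $\int_{\cU^+}\prod_j\varphi_j(u_j-Y_j(v))\,du\ge1/2$. Lemmas \ref{mean} and \ref{major} therefore give, for every event $\mathcal E$,
\begin{equation}\label{transfer}
\PP\big((Y_j(v))_{r<j\le k}\in\cU,\ \mathcal E\big)\ll\gamma^+(\cU^+)\sup_F\PP_F(\mathcal E),
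\end{equation}
where $F$ involves only the blocks $r<j\le k$.

On long intervals, the covariances $\rho_j(v)$ need not be small for all large $v$. An average bound is enough.

\begin{lemma}\label{corr}
For $H\ge1$, we have $\int_{-H}^H\rho_j(v)^2\,dv\ll e^{-j}+He^{-e^j/6}$.
\end{lemma}

\begin{proof}
The squares of primes are absorbed by the second term. A Fej\'er majorant bounds the rest by a constant times
$$H\sum_{\substack{p,p'\in\cP_j\\|\log(p/p')|\le1/(\ell H)}}\frac1{pp'}.$$
For given $p$, the sum of $1/p'$ is $O(e^{-j}/H+p^{-1/2})$. This follows from Chebyshev's estimate if $\ell H\le1$. Otherwise, it follows from the Brun--Titchmarsh inequality on an interval of length $Cp/(\ell H)+\sqrt p$. Sum over $p$.
\end{proof}

We also need ballot estimates. They are of a classical type, and we include the proof for the sake of uniformity in $y$.

\begin{lemma}\label{ballot}
Let $1\le N\le n$ and $\ih=\min(i,N-i)$. Let $W_i=g_1+\dots+g_i$, where the $g_i$ are independent centered Gaussian variables of variances at least $1/2$, with total variance at most $N/2+1$.
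\begin{itemize}
\item[(a)] For $x,y\ge1$, the probability that $W_i\le y+\kappa i+\ih^{1/4}$ for all $i$ and $|W_N-(y+\kappa N-x)|\le1$ is
$$\ll xy\exp\Big(-N-2\kappa(y-x)-\frac{(|y-x|-3)_+^2}{N+2}\Big).$$
\item[(b)] Suppose that all variances are $1/2$, $N=n-2r$ and $1\le y\le An$. The probability that
\begin{equation}\label{corridor}
W_i\le y+\kappa i-\ih^{1/4}\ \text{ and }\ |g_i|\le(r+\ih)^2\ \text{ for all }i,\qquad W_N\ge y+\kappa N-2,
\end{equation}
is $\gg e^{-N}\widetilde\Psi(y)$, where $\widetilde\Psi(y)=ye^{-2\kappa y-y^2/N}$.
\end{itemize}
\end{lemma}

\begin{proof}
First let $\beta$ be a Brownian bridge from $y>0$ to $x>0$ on $[0,D]$, with mean $l$. Let $f(t)=C_1((1+\min(t,D-t))^{1/4}-1)$, with $C_1$ a large constant. The measure $\mu=-f''$ is positive on $(0,D)$, and both $\int f'^2$ and $\int\min(t,D-t)^{1/2}d\mu$ are bounded. By the Cameron--Martin formula, the law of $\beta\pm f$ has density
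$$\exp\Big(\pm\int(\beta-l)\,d\mu-\frac12\int f'^2\Big)$$
with respect to that of $\beta$.

The bridge is positive with probability $1-e^{-2xy/D}$. Conditionally on this, it is a three-dimensional Bessel bridge (see \cite{RY}). It can then be written $|\mathbf l+\mathbf b|$, where $\mathbf b$ is a centered bridge in $\mathbb R^3$ and $\mathbf l$ is an independent affine path with endpoints of norms $y$ and $x$. Since $|\mathbf l|\le l$, we have $\beta-l\le|\mathbf b|$. By Jensen's inequality, $\exp\int|\mathbf b|\,d\mu$ has bounded expectation. Hence
\begin{equation}\label{bridge}
\bP(\beta+f>0)\ll xy/D,\qquad\bP(\beta-f>0,\ \beta-f\in\mathcal E)\gg\min(1,xy/D),
\end{equation}
for every set of paths $\mathcal E$ of probability at least $1/2$ for the Bessel bridge.

Now write $W_i=B_{t_i}$, with $B$ a Brownian motion and $i/2\le t_i\le i/2+1$. Given $W_N$, the process $\beta(t)=y+2\kappa t-B_t$ is a bridge on $[0,t_N]$.

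In (a), we have $\beta(t_i)\ge-\ih^{1/4}$. Given these values, with probability bounded below, $\beta$ stays within $(1+\ih)^{1/4}$ of its chord on every $[t_{i-1},t_i]$. In that case $\beta+C+f>0$. By \eqref{bridge}, the barrier condition has conditional probability $O(xy/N)$. The density of $W_N$ at $\kappa N+w$ is
$$\ll N^{-1/2}\exp\Big(-\frac{(\kappa N+w)^2}{N+2}\Big)\ll N^{-1/2}\exp\Big(-\kappa^2N-2\kappa w-\frac{(w-2\kappa)^2}{N+2}\Big).$$
Finally, $N^{-3/2}e^{-\kappa^2N}\ll e^{-N}$, because $(\log N)/N\ge(\log n)/n$ for $3\le N\le n$.

In (b), restrict to $\beta(t_N)\in[1,2]$. Let $\mathcal E$ require that the increment on each $[t_{i-1},t_i]$ has modulus at most $r+\ih$. The increments of $\mathbf l$ are $O(1)$, so $\mathcal E$ has probability at least $1/2$ for large $r$. As $f(t_i)\ge\ih^{1/4}$, the second event in \eqref{bridge} implies \eqref{corridor}. The probability is thus $\gg yN^{-3/2}e^{-(\kappa N+y)^2/N}\asymp e^{-N}\widetilde\Psi(y)$.
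\end{proof}

\section{The upper bound in the main theorem}\label{s:upper}

Define
$$\mathcal M_r(H)=\sup_{|v|\le H}\big(\cL(\tau+\ell v)-Y_{\le r}(v)\big),\qquad S_j(v)=\sum_{r<i\le j}Y_i(v).$$

\begin{proposition}\label{upper}
Let $0<A<\lambda_\theta/2-1$, or let $A>0$ be arbitrary under the Riemann hypothesis. There exists $r$ such that $\PP(\mathcal M_r(1)>\kappa n+y)\ll\Psi(y)$ for $1\le y\le An$.
\end{proposition}

\begin{proof}
Choose $2(1+A)<\lambda'<\lambda$ with $\lambda$ allowed in Proposition \ref{key}. Fix $\delta$, $r_0$ and $r$ accordingly; constants may now depend on $r$. Set
$$b_j=y+\kappa j+\jb^{1/4},\qquad\Delta_j=\begin{cases}j+y,&j\le n/2,\\(n-j)^2,&j>n/2.\end{cases}$$
Then $\Delta_j\le(n-j)^2$ and $\sum_{i\le j}e^i\Delta_i\ll e^j\Delta_j$. Let $\mathcal G_k(v)$ be the event that $D_j(v)\le\Delta_j$ and $S_j(v)\le b_j$ for all $r<j\le k$.

\emph{Step 1: the first half of the blocks.} By Lemma \ref{local} and a covering argument, the probability that $D_j(v)>\Delta_j$ for some $0\le j\le n/2$ and $|v|\le2$ is
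$$\ll\sum_je^je^{-c(j+y)^2}\ll\Psi(y).$$

\emph{Step 2: crossing the barrier.} Let $r<j\le n-r$. Suppose that for some $|v|\le2$, the event $\mathcal G_{j-1}(v)$ holds, $D_j(v)\le\Delta_j$, and $S_j(v)>b_j$. On an interval of length $ce^{-j}/\Delta_j$ around $v$, we then have
$$|Y_i|\le\Delta_i\quad(r<i\le j),\qquad S_i\le b_i+1\quad(r<i<j),\qquad b_j-1\le S_j\le b_j+\Delta_j+2.$$
By Markov's inequality for the measure of the set of such points, the probability of our supposition is at most $Ce^j\Delta_j$ times the largest probability of these inequalities at one point.

We bound the latter by \eqref{transfer} and Lemma \ref{ballot}(a), with $N=j-r$ and starting height $y'=y+C\Delta_j\ll y\Delta_j$. This is allowed because $\bar\imath^{1/4}\le r^{1/4}+\jb^{1/4}+\min(i-r,j-i)^{1/4}$. We need $O(\Delta_j)$ values of $x$, all with $x\ll\Delta_j$ and $y'-x\ge y+\jb^{1/4}$. Summing over $j$, we obtain
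$$\ll\sum_j\Delta_j^4\,y\exp\Big(-2\kappa y-\jb^{1/4}-\frac{(y-3)_+^2}j\Big)\ll\Psi(y)\sum_j\jb^8e^{-\jb^{1/4}}\ll\Psi(y).$$
For $j\le n/2$, we used $1/j\ge1/n+1/(2j)$ and $(j+y)^4e^{-(y-3)_+^2/(2j)}\ll j^4$.

\emph{Step 3: staying below the barrier.} Suppose that $\mathcal M_r(1)>\kappa n+y$ and that neither of the previous events occurs. Then $|Y_{\le r}'|\ll y$ on $[-2,2]$. By \eqref{lip}, on a subset of $[-2,2]$ of measure $\gg e^{-n}$,
\begin{equation}\label{high}
\cL^+(\tau+\ell v)-Y_{\le r}(v)\ge\kappa n+y-C.
\end{equation}
Let $\mathcal I_k(v)=\{D_{k+1}(v)>\Delta_{k+1}\}$ for $k<n-r$, and let $\mathcal I_{n-r}(v)$ be the sure event. At every $v\in[-2,2]$, the event $\mathcal G_k(v)\cap\mathcal I_k(v)$ holds for some $n/2-1\le k\le n-r$. A bounded translation changes the law of $\tau$ by $O(1/T)$ in total variation. The probability under consideration is therefore
\begin{equation}\label{sumk}
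\ll e^n\sum_k\PP\big(\mathcal G_k,\ \mathcal I_k,\ \eqref{high}\text{ holds at }v=0\big)+L/T.
\end{equation}

Put $d=n-k$. For $F$ as in \eqref{transfer} and real $x\le n^{7/2}$, we claim that
\begin{equation}\label{rest}
\PP_F(\mathcal R_k,\ \mathcal I_k,\ R_k^+>x)\ll e^{-\lambda'x-d^2}.
\end{equation}
For $x\ge d^3$, this follows from Proposition \ref{key}. For $x<d^3$, it is trivial if $d=r$. Otherwise it follows from Lemma \ref{local}, which gives $\PP_F(\mathcal I_k)\ll e^{-cd^4}$.

Let $y'=y+d^{1/4}+2r$, and split $\mathcal G_k$ according to the integer part $x$ of $y'+\kappa(k-r)-S_k$. On $\mathcal G_k$, we have $1\le x\ll n^3$ and $\mathcal R_k$ holds. Moreover, \eqref{high} implies $R_k^+>x-C$. Since $(y-x-4)_+^2\ge y^2-2y(x+4)$, Lemma \ref{ballot}(a) bounds the $\gamma^+$-measure of the corresponding enlarged set by
$$O\big(xd\,e^{-k}\,\Psi(y)\,e^{2(1+A)x}\big).$$
By \eqref{transfer} and \eqref{rest}, the quantity \eqref{sumk} is
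$$\ll\Psi(y)\sum_{d\ge r}de^{d-d^2}\sum_{x\ge1}xe^{(2+2A-\lambda')x}+L/T\ll\Psi(y).\qedhere$$
\end{proof}

\section{The lower bound in the main theorem}\label{s:lower}

\begin{proposition}\label{lower}
For all $A,\eta>0$, there exist $r$ and $C$ such that, for $n$ large, $1\le y\le An$ and $1\le H\le\sqrt T$,
$$\PP\big(\mathcal M_r(H)\ge\kappa n+y-C\big)\ge\frac{1-\eta}{1+\eta/(H\Psi(y))}.$$
\end{proposition}

\begin{proof}
Fix $\delta,r_0$ for $\lambda=2$ in Proposition \ref{key}. Let $r$ be large and $N=n-2r$. In this proof, implied constants do not depend on $r$. It suffices to prove the result with $\widetilde\Psi$ in place of $\Psi$. Indeed, $\widetilde\Psi(y)\ge\Psi(y)/2$ for $y\le\sqrt n$, and $\widetilde\Psi(y-6A^2r)\ge\Psi(y)$ for larger $y$.

Let $\cU$ be the set of vectors $(u_j)_{r<j\le n-r}$ such that $g_i=u_{r+i}$ satisfies \eqref{corridor}. On $\cU$, we have $|u_j|\le\jb^2$, and Lemma \ref{ballot}(b) gives $\gamma(\cU)\gg e^{-N}\widetilde\Psi(y)$. Define
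$$\Pi(v)=\int_{\cU}\prod_j\varphi_j(u_j-Y_j(v))\,du\in[0,1],\qquad Z=\int_{-H/2}^{H/2}\Pi(v)\,dv.$$

\emph{The first moment.} Write $f_j,e_j$ for the polynomials of Lemma \ref{major} at $(u_j,v)$. As in the Brun--Hooley sieve,
$$\prod_jf_j-3\sum_ie_i\prod_{j\ne i}f_j\le\prod_j\varphi_j(u_j-Y_j(v))\le\prod_jf_j.$$
Lemmas \ref{mean} and \ref{major} give $\EE\Pi(v)=(1+O(1/r))\gamma(\cU)$.

Call $v$ \emph{good} if $D_j(v)\le r$ for all $j\le r$ and
$$\cL^-(\tau+\ell v)-Y_{\le r}(v)\ge y+\kappa N-3-C_{r^3},$$
with $C_x$ as in Proposition \ref{key}. We claim that
\begin{equation}\label{bad}
\EE[\Pi(v)\mathbf 1_{v\text{ is not good}}]\ll\gamma(\cU)/r.
\end{equation}
Translating $\tau$ costs $O(T^{-1/2})$, so we may take $v=0$. Fix $u\in\cU$. If $|u_j-Y_j|>\jb^{-2}$ for some $j$, then
$$\varphi_j(u_j-Y_j)\le\jb^5e^{-\jb^6/2}\le\jb^{-2}\gamma(u_j).$$
Majorizing the other factors by the $f_i$, we see that these cases contribute $O(\gamma(\cU)/r)$. In the remaining case, $\mathcal R_{n-r}$ holds and $S_{n-r}\ge y+\kappa N-3$. If $0$ is not good, then either $R^-_{n-r}<-C_{r^3}$, or $D_j>r$ for some $j\le r$. Under $\PP_F$ with $F=\prod f_j$, this has probability $O(1/r)$ by Proposition \ref{key} and Lemma \ref{local}. This proves \eqref{bad}.

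Let $Z'$ be the part of $Z$ coming from good points. We have shown that $\EE Z'=(1+O(1/r))H\gamma(\cU)$.

\emph{The second moment.} Let $\cU_j$ be the projection of $\cU$ on the coordinates beyond $j$. Thus $\cU_r=\cU$, and we set $\gamma(\cU_{n-r})=1$. Given $v,v'$, let $j\in(r,n-r]$ be the largest index with $|\rho_j(v-v')|>\jb^{-6}$, or let $j=r$ if there is none. Integrating out the first coordinates gives
$$\Pi(v')\le\int_{\cU_j}\prod_{i>j}\varphi_i(u_i-Y_i(v'))\,du.$$
By Lemmas \ref{mean} and \ref{major}, $\EE[\Pi(v)\Pi(v')]\le(1+O(1/r))\gamma(\cU)\gamma(\cU_j)$. Lemma \ref{corr} now yields
\begin{equation}\label{second}
\frac{\EE Z^2}{H^2\gamma(\cU)^2}\le1+O(1/r)+C\sum_{r<j\le n-r}\jb^{12}\Big(\frac{e^{-j}}H+e^{-e^j/6}\Big)\frac{\gamma(\cU_j)}{\gamma(\cU)}.
\end{equation}

To estimate $\gamma(\cU_j)$, put $\Sigma_i=\sum_{i<l\le n-r}(u_l-\kappa)$. For $u\in\cU$, the conditions \eqref{corridor} imply
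$$\Sigma_i\ge(\bar\imath-r)^{1/4}-2\quad(i\ge j),\qquad\Sigma_j\ge y-2-j^3.$$
The walk with steps $u_{j+1},\dots,u_{n-r}$ therefore satisfies the conditions of Lemma \ref{ballot}(a), with $x=3$ and starting height $\lceil\Sigma_j\rceil+3$. This height is at least $y_j=\max(1,(\jb-r)^{1/4},y-j^3)$. Summing over its possible values gives $\gamma(\cU_j)\ll e^{-(n-r-j)}\widetilde\Psi(y_j)$. Hence
$$\frac{\gamma(\cU_j)}{\gamma(\cU)}\ll e^{j-r}\min\bigg(\frac{e^{-(\jb-r)^{1/4}}}{\widetilde\Psi(y)},\ e^{Cj^3}\bigg).$$
In \eqref{second}, use the first bound with $e^{-j}/H$ and the second with $e^{-e^j/6}$. The Cauchy--Schwarz inequality then gives
$$\PP(Z'>0)\ge\frac{(\EE Z')^2}{\EE Z^2}\ge\frac{1-O(1/r)}{1+O\big(r^{12}e^{-r}/(H\widetilde\Psi(y))\big)}.$$
If $Z'>0$, there is a good point in $[-H/2,H/2]$. Within distance $1/(\ell L)$ of it, $Y_{\le r}$ changes by $o(1)$. So \eqref{lip} gives $\mathcal M_r(H)\ge\kappa n+y-O_r(1)$. It remains to take $r$ large in terms of $\eta$.
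\end{proof}

We can now deduce the two theorems.

\begin{proof}[Proof of Theorem \ref{tail}]
Take $\ell=1$, so that $Y_{\le r}=O_r(1)$. Apply Proposition \ref{upper}, and Proposition \ref{lower} with $H=1$ and $\eta=1/2$, both with a slightly larger $A$. Bounded changes of $y$ change $\Psi(y)$ by bounded factors, and the upper bound is trivial for bounded $y$. Finally, $\Psi(y)$ has the order stated in the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Outside an event of probability $2^{-J}$, the point $UT$ lies in one of the intervals $[2^{-i}T,2^{1-i}T]$ with $1\le i\le J$. Replacing $T$ by $2^{-i}T$ changes the deterministic part of $m(T,h)$ by $O_J(1)$. After slightly increasing $E$, it is therefore enough to prove the theorem with $\tau$ in place of $UT$.

Suppose first that $h\ge1$, and take $\ell=1$. The number $y_*=m(T,h)-\kappa n$ satisfies
$$2\kappa y_*+y_*^2/n=\log\big(h\log(2+h)\big)+O(1).$$
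For a suitable constant $C_0$, the number $y_0=y_*+C_0$ thus satisfies
$$1\le y_0\le(\sqrt{1+E}-1+o(1))n,\qquad y_0\asymp\log(2+h),\qquad h\Psi(y_0)\asymp1.$$
Proposition \ref{lower}, with $H=h$ and $y=y_0$, gives the lower bound with probability arbitrarily close to $1$. For the upper bound, note that $E<E_\theta$ means $\sqrt{1+E}<\lambda_\theta/2$. Apply Proposition \ref{upper} to $O(h)$ translates of $[-1,1]$. For fixed $x\ge0$ and $T$ large, the supremum exceeds $\kappa n+y_0+x+O(1)$ with probability
$$\ll h\Psi(y_0+x)+h^2/T\ll e^{-x/2}.$$

Suppose now that $h<1$, and take $\ell=h$. Then $n$ is large if $h\log T$ is, and
$$\kappa n=\log(hL)-\tfrac34\log\log(hL)+O(1).$$
Propositions \ref{upper} and \ref{lower}, with $H=1$, bound $\mathcal M_r(1)-\kappa n$ above and below with probability arbitrarily close to $1$, each for a suitable fixed $r$. For every fixed $r$, the variables
$$\sup_{|v|\le1}\bigg|Y_{\le r}(v)-\Re\Big(e^{-i\theta}\sum_{p\le e^{1/h}}p^{-1/2-i\tau}\Big)\bigg|$$
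are tight. Indeed, Lemma \ref{local} controls $Y_1,\dots,Y_r$ and the derivative of $Y_0$, while the squares of primes in $Y_0(0)$ have bounded second moment by Lemma \ref{mean}. This completes the proof.
\end{proof}

\end{document}
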